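\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\cc}{\mathsf c}
\newcommand{\dd}{\mathsf d}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cI}{\mathcal I}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cH}{\mathcal H}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\title{The exact constant in the strong approximation\\ of multidimensional random walks}
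\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $S_n$ be a random walk in $\R^d$ with centered steps, covariance matrix $\Sigma$, and a cumulant generating function $\varphi$ that is finite near the origin. By theorems of Koml\'os, Major and Tusn\'ady, Einmahl, and Zaitsev, $S_n$ can be coupled with a Brownian motion $W$ so that $S_n-W(n)=O(\log n)$ almost surely. We find the best constant in this estimate for every dimension, every such step distribution and every norm. It equals
\[
c_*=\sup_{t\ne0}\frac1{2\|t\|_*}\left|1-\frac{\ip t{\Sigma t}}{2\varphi(t)}\right|,
\]
where $\|\cdot\|_*$ is the dual norm. Hence the whole walk can be approximated as accurately as its worst one-dimensional projection. In particular, $c_*\le B/4$ for steps of norm at most $B$, whatever the dimension. No smoothness, symmetry or third moment condition is imposed. The proof combines a Gaussian divergence equation, which we solve with the help of a Hilbert-type inequality, with a matching of large deviation events.
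\end{abstract}

\section{Introduction and statement of results}

\subsection{Introduction}
A statistic computed from a long series of independent vector-valued observations is often calibrated by pretending that the observations are Gaussian. One way to justify this is to put the true and the Gaussian observations on one probability space so that their partial sums stay close. How close can they be kept?

Let $X,X_1,X_2,\ldots$ be independent identically distributed (i.i.d.)\ random vectors in $\R^d$ with mean zero and nonsingular covariance matrix $\Sigma$. Assume that
\begin{equation}\label{eq:cramer}
\varphi(t):=\log\E e^{\ip tX}<\infty\quad\text{for all $t$ in a neighborhood of $0$.}
\end{equation}
Put $S_k=X_1+\dots+X_k$, and let $W$ be a Brownian motion with covariance $\Sigma$. Fix any norm $\|\cdot\|$ on $\R^d$, with dual norm $\|\cdot\|_*$. The error of a coupling of $S$ and $W$ is
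\[
\Delta_n=\max_{k\le n}\|S_k-W(k)\|.
\]

The optimal order of $\Delta_n$ is known. For $d=1$, Koml\'os, Major and Tusn\'ady \cite{KMT} constructed a coupling with $\Delta_n=O(\log n)$ a.s., and Sakhanenko \cite{Sakh} made the dependence on the distribution explicit up to an absolute factor. Einmahl \cite{Ein} obtained this rate for $d\ge2$ under smoothness assumptions, which Zaitsev \cite{Z98} removed. For the Euclidean norm and any $\alpha>0$, the bound in \cite[Corollary~3]{Z02} reads
\begin{equation}\label{eq:zaitsev}
\limsup_{n\to\infty}\frac{\Delta_n}{\log n}\le C(\alpha)\,\sigma\tau\,d^{23/4+\alpha}\max(1,\log d)\quad\text{a.s.}
\end{equation}
Here $\sigma^2$ is the largest eigenvalue of $\Sigma$, and $\tau\ge1$ controls the cumulants of $\Sigma^{-1/2}X$. In the other direction, results of B\'artfai \cite{Bar} and of Erd\H os and R\'enyi \cite{ER} exclude $\Delta_n=o(\log n)$ unless $X$ is Gaussian.

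Less is known about the constant. Bretagnolle and Massart \cite{BM} gave numerical constants for the empirical process. Chatterjee \cite{Ch} and Bhattacharjee and Goldstein \cite{BG} treated certain real steps of finite support by Stein's method, and Ye and Austern \cite{YA} derived computable bounds of order $\log^2n$ for bounded real steps. Recently, Fang, Su, Wang and Wang \cite{FSWW} proved a dimension-free bound, of polynomial order in $n$, under four moments. None of these results identifies the optimal constant. We determine it under \eqref{eq:cramer} alone.

\subsection{The optimal constant}
With the convention $1/\infty=0$, define
\begin{equation}\label{eq:cstar}
c_*=c_*(X)=\sup_{t\ne0}\frac1{2\|t\|_*}\left|1-\frac{\ip t{\Sigma t}}{2\varphi(t)}\right|.
\end{equation}
Equivalently, $c_*$ is the least $c$ for which the two-sided Bernstein inequality
\begin{equation}\label{eq:bern}
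\frac{\ip t{\Sigma t}}{2(1+2c\|t\|_*)}\le\varphi(t)\le\frac{\ip t{\Sigma t}}{2(1-2c\|t\|_*)_+},\qquad t\in\R^d,
\end{equation}
holds. It is finite, by Taylor's formula at $0$ and because $\varphi$ grows at least linearly.

\begin{theorem}\label{th:main}
Assume \eqref{eq:cramer}. Every coupling of $S$ and $W$ satisfies $\liminf_{n\to\infty}\Delta_n/\log n\ge c_*$ a.s. There is a coupling for which
\[
\lim_{n\to\infty}\frac{\Delta_n}{\log n}=c_*\quad\text{a.s.}
\]
\end{theorem}

The lower bound is the classical Erd\H os--R\'enyi obstruction, applied to projections. The content of the theorem is that there is no other obstruction. We deduce this from a tail estimate.

\begin{theorem}\label{th:tail}
Assume \eqref{eq:cramer}. For every $\eps>0$ there is $\La_0$ such that, for each $\La\ge\La_0$ and each $n\ge1$, some coupling satisfies
\[
\P\Big[\inf_{a\in\R^d}\max_{0\le k\le n}\|S_k-W(k)-a\|>(c_*+\eps)\La\Big]\le ne^{-\La}.
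\]
\end{theorem}

\subsection{Dependence on the dimension}
Splitting the supremum in \eqref{eq:cstar} into rays gives a Cram\'er--Wold principle for strong approximation.

\begin{corollary}
The optimal constant for $X$ is the supremum, over $\|v\|_*=1$, of the optimal constants for the real random variables $\ip vX$.
\end{corollary}

Thus no dimensional factor of the kind appearing in \eqref{eq:zaitsev} is needed. For bounded steps we obtain a universal value.

\begin{corollary}\label{cor:bounded}
If $\|X\|\le B$ a.s., then $c_*\le B/4$. The factor $1/4$ cannot be lowered.
\end{corollary}

\subsection{Examples}
\subsubsection{Real steps}
For $X=\pm1$ with equal probabilities, letting $t\to\infty$ in \eqref{eq:cstar} and using Corollary~\ref{cor:bounded} gives $c_*=1/4$. For a centered standard exponential variable, $\varphi(t)=-t-\log(1-t)$ satisfies \eqref{eq:bern} with $c=1/2$, and $\varphi(1)=\infty$. Hence $c_*=1/2$.

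\subsubsection{Independent coordinates}
Let $X$ have independent coordinates, and take the $\ell^p$ norm, $1\le p\le\infty$. Adding the inequalities \eqref{eq:bern} for the coordinates shows that $c_*$ is the largest of their constants. For example, if $X$ is uniform on $\{-1,1\}^d$, even the \emph{sum} of the $d$ absolute coordinate errors can be kept below $(\frac14+o(1))\log n$.

\subsection{Remarks}
Our results are asymptotic in $n$ for a fixed distribution. The threshold $\La_0$ depends on the distribution, the norm and the dimension, and we do not estimate it. The couplings come from a duality theorem and are not explicit.

\section{Notation and strategy of the proof}
A linear change of variables only changes the norm, so we assume $\Sigma=\Id$. The Euclidean norm is $|\cdot|$. The letter $C$ denotes constants, not always the same, that depend only on $d$, the norm and the law of $X$. The parameter $\eps$ is small. The parameter $\La$ plays the role of $\log n$ and tends to infinity after all others have been fixed.

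A \emph{walk} is a process $S(t)$, $t\in\R$, with $S(0)=0$ and the following properties for some integer time step $\ell$. It is linear on the intervals $[k\ell,(k+1)\ell]$, and its increments over them are i.i.d.\ with mean zero, covariance $\ell\,\Id$ and an exponential moment. We put
\[
\varphi(t)=\ell^{-1}\log\E e^{\ip t{S(\ell)}},\qquad \kappa(t)=\ell^{-1}\E\ip t{S(\ell)}^3,\qquad I(s)=\sup_t\big(\ip ts-\varphi(t)\big).
\]
The symmetric trilinear form associated with $\kappa$ is also denoted by $\kappa$. Objects belonging to a second walk $\tilde S$ carry a tilde. We regard $W$ as a walk by interpolating it at the integers.

In Section~\ref{sec:rate} we identify $c_*$ as a distance $\cc(S,W)$ between rate functions. The upper bound is then proved in three steps.

\medskip\noindent\textsc{Step 1.} On intervals much longer than $\La$, two walks differ mainly through their third cumulants. Each dyadic scale then produces an error of order one, and there are about $\La$ scales. So typical fluctuations compete with rare events. In Section~\ref{sec:cubic} we show, in a linearized setting, that both together cost no more than the rare events alone.

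\medskip\noindent\textsc{Step 2.} In Section~\ref{sec:long} we integrate this estimate. It yields a coupling of two walks on a grid of mesh $T\La$, with $T$ large, whose error is about $\cc(S,\tilde S)\La$.

\medskip\noindent\textsc{Step 3.} In Section~\ref{sec:short} we fill in the gaps by matching large deviation events. We lose a constant factor when such an event lies near a grid point or has length comparable to the mesh. In Section~\ref{sec:final} we make this loss negligible by passing from $S$ to $W$ through many intermediate walks and changing the grid each time.

\section{Results on rate functions}\label{sec:rate}

\subsection{Classical tools}
We use Cram\'er's theorem, Varadhan's lemma and the Chernoff bound for compact convex sets \cite{DZ}, Hardy's inequality \cite{HLP}, and the following three results.

\emph{Strassen's theorem} \cite{Str}. Let $\mu,\tilde\mu$ be probability measures on Polish spaces and let $\mathcal R$ be a closed relation. If $\mu(A)\le\tilde\mu(\mathcal R(A))+\delta$ for all compact $A$, then some coupling gives $\mathcal R$ probability at least $1-\delta$.

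\emph{Gaussian isoperimetry} \cite{Bor}. If $A$ has standard Gaussian measure at least $1/2$, then the set of points at distance more than $r$ from $A$ has measure at most $e^{-r^2/2}$.

\emph{The Erd\H os--R\'enyi law} \cite{ER,DD}. Consider a centered real random walk with an exponential moment and rate function $I$. For $\alpha>0$ and $l=\lfloor\alpha^{-1}\log n\rfloor$, we have $\max_{k\le n-l}(S_{k+l}-S_k)/l\to\sup\{s:I(s)\le\alpha\}$ a.s.

\subsection{A distance between walks}
Let $h(\alpha,\cdot)$ be the support function of the compact convex set $K(\alpha)=\{I\le\alpha\}$. By convex duality,
\begin{equation}\label{eq:dual}
h(\alpha,v)=\inf_{\lambda>0}\frac{\alpha+\varphi(\lambda v)}\lambda,\qquad\varphi(v)=\sup_{\alpha>0}\big(h(\alpha,v)-\alpha\big).
\end{equation}
The function $I$ is analytic near $0$. As $s\to0$ and $\alpha\to0$,
\begin{equation}\label{eq:taylor}
I(s)=\frac{|s|^2}2-\frac{\kappa(s)}6+O(|s|^4),\qquad
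h(\alpha,v)=\sqrt{2\alpha}\,|v|+\frac{\alpha\kappa(v)}{3|v|^2}+O(\alpha^{3/2}|v|).
\end{equation}
These two expansions are equivalent for any nonnegative convex function $I$. Indeed, both say that $\partial K(\alpha)$ is within $O(\alpha^{3/2})$ of the surface $\{(\sqrt{2\alpha}+\alpha\kappa(u)/3)u:|u|=1\}$. Define
\[
\cc(S,\tilde S)=\cc(I,\tilde I)=\sup_{\alpha>0}\ \sup_{\|v\|_*=1}\frac{|h(\alpha,v)-\tilde h(\alpha,v)|}{2\alpha}.
\]
Write $\cc$ for this number. By \eqref{eq:taylor},
\begin{equation}\label{eq:kappa}
|\kappa(v)-\tilde\kappa(v)|\le6\cc\,\|v\|_*|v|^2.
\end{equation}
The Hausdorff distance between $K(\alpha)$ and $\tilde K(\alpha)$ is at most $2\cc\alpha$. So, whenever $I(s)<\infty$, there is $u$ with
\begin{equation}\label{eq:move}
\|u\|\le2\cc\,I(s),\qquad\tilde I(s+u)\le I(s).
\end{equation}

\begin{lemma}\label{lem:lower}
For the walk with steps $X_k$ we have $\cc(S,W)=c_*$. The lower bound in Theorem~\ref{th:main} holds.
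\end{lemma}
\begin{proof}
Inserting \eqref{eq:bern} into the first formula in \eqref{eq:dual} gives $|h(\alpha,v)-\sqrt{2\alpha}|v||\le2c\alpha\|v\|_*$. Inserting this inequality into the second formula gives back \eqref{eq:bern}. Hence $\cc(S,W)=c_*$. Increments of $S$ and $W$ up to time $n$ differ by at most $2\Delta_n$. For $\|v\|_*=1$, the Erd\H os--R\'enyi law for $\ip vS$ and $\ip vW$ therefore gives
\[
\liminf_{n\to\infty}\frac{2\alpha\Delta_n}{\log n}\ge\big|h(\alpha,v)-\sqrt{2\alpha}|v|\big|\quad\text{a.s.}
\]
Divide by $2\alpha$ and take the supremum over a countable dense set of $(\alpha,v)$.
\end{proof}

Call a walk \emph{regular} if its distance from $W$ is at most $c_*+1$. Comparing its level sets with Euclidean balls, we get
\begin{equation}\label{eq:regular}
I(s)\ge C^{-1}\min(|s|^2,|s|)\ \text{ for all }s,\qquad\big|I(s)-\tfrac12|s|^2\big|\le C|s|^3\ \text{ for }|s|\le1/C.
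\end{equation}
Two regular walks satisfy
\begin{equation}\label{eq:ratio}
\tilde I(s)\le(1+C\cc|s|)\,I(s),\qquad|s|\le1/C.
\end{equation}
Indeed, by \eqref{eq:move} and \eqref{eq:regular}, $s=(1+\delta)y$ with $\delta=C\cc|s|\le1$ and $\tilde I(y)\le I(s)$. By convexity, $\tilde I(s)\le\tilde I(y)+\delta\tilde I(2y)\le(1+5\delta)\tilde I(y)$.

\subsection{Intermediate walks}
\begin{lemma}\label{lem:chain}
For every $m\ge1$ and $\eps\in(0,1)$ there are regular walks $S=S^0,S^1,\ldots,S^m=W$ with $\cc(S^{i-1},S^i)<(c_*+\eps)/m$ for all $i$.
\end{lemma}
\begin{proof}
For $0\le\theta\le1$, the sets $K_\theta(\alpha)=(1-\theta)K(\alpha)+\theta\{s:|s|^2\le2\alpha\}$ are the level sets of a convex function $I_\theta$, which is finite if $\theta>0$. Their support functions are affine in $\theta$, so $\cc(I_\theta,I_{\theta'})=|\theta-\theta'|c_*$. It suffices to approximate each $I_\theta$, $0<\theta<1$, in the distance $\cc$ by rate functions of walks.

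We first smooth $I_\theta$ at the origin. It satisfies \eqref{eq:taylor} with cubic form $(1-\theta)\kappa$. So, for large $A$, the polynomial $P(s)=|s|^2/2-(1-\theta)\kappa(s)/6-A|s|^4$ is convex and satisfies $|s|^4\le I_\theta-P\le2A|s|^4$ on a small ball. For small $\delta$, put $J=\max(P,I_\theta-\delta^4)$ on this ball and $J=I_\theta-\delta^4$ outside it. Then $J$ is convex, $J=P$ near $0$, and
\[
K_\theta(\alpha)\subset\{J\le\alpha\}\subset K_\theta\big(\alpha+O(\min(\delta^4,\alpha^2))\big).
\]
The support function of $K_\theta(\alpha)$ is concave in $\alpha$, with slope $O(1+\alpha^{-1/2})$. Hence $\cc(J,I_\theta)=O(\delta)$.

Now let $\xi_\ell$ have density proportional to $e^{-\ell J(x/\ell)}$. By Laplace's method, $\ell^{-1}\log\E e^{\ip t{\xi_\ell}}$ converges to the conjugate $J^*(t)$ in the interior of the domain of $J^*$. It is infinite outside the closure of this domain. Near $0$ it converges with all derivatives, because $J$ is analytic there with Hessian $\Id$ at $0$. In particular, $\xi_\ell$ has mean $o(\ell)$ and covariance $\ell(\Id+o(1))$. Standardizing $\xi_\ell$ therefore gives a walk with time step $\ell$ and the same limiting properties.

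Let $h_\ell$ and $h_J$ belong to this walk and to $J$. By \eqref{eq:dual} and the monotonicity of $\varphi(\lambda v)/\lambda$, we have $h_\ell(\alpha,v)/\alpha\to h_J(\alpha,v)/\alpha$ for each $\alpha\in(0,\infty]$. (The value at $\alpha=\infty$ is the gauge of the domain of the cumulant generating function.) These functions are monotone in $\alpha$ and convex in $v$, so the convergence is uniform for $\alpha\ge\alpha_0$ and $\|v\|_*=1$. For $\alpha\le\alpha_0$, the difference is $o(1)+O(\sqrt{\alpha_0})$ by \eqref{eq:taylor}, whose remainder is uniform in $\ell$. Let $\ell\to\infty$ and then $\alpha_0\to0$.
\end{proof}

\section{The cost of the third cumulant}\label{sec:cubic}
Let $w$ be a standard Brownian motion in $\R^d$, indexed by $\R$. A \emph{test function} is a Lipschitz function $F$ of $(w(0),\ldots,w(N))$ that is unchanged when the same vector is added to all its arguments. Random vectors $D(0),\ldots,D(N)$ form a \emph{field for} a random variable $H$ if
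\[
\E[FH]=\E\sum_{t=0}^N\ip{D(t)}{\nabla_tF}\quad\text{for all test functions }F.
\]
For a homogeneous polynomial $P$ in standard Gaussian variables, $\wick P$ is its Wick ordering, that is, its projection onto the Hermite polynomials of the same degree. If $P$ is quadratic, $\wick P=P-\E P$.

\begin{proposition}\label{prop:cubic}
Let $\kappa$ be a cubic form with $|\kappa(v)|\le\|v\|_*|v|^2$, and let $\eps>0$. For large $\La$ and all $N\le e^\La$, the variable $\sum_{i=1}^N\wick{\kappa(w(i)-w(i-1))}$ has a field with
\[
\E\Big(\max_t\|D(t)\|-(1+\eps)\La\Big)_+\le Ne^{-\La}.
\]
\end{proposition}

As in the dyadic scheme of \cite{KMT}, we proceed from long intervals to short ones. We split each interval into a large number $M$ of parts, and we adapt each splitting to the error made so far. Let $\eta$ be a small power of $1/2$, and put $M=2^{1/\eta^2}$. In this section, $C'$ denotes constants that may also depend on $\eps$ and $M$.

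\subsection{Two quadratic forms}
Identify $\xi\in\R^M$ with the step function equal to $\xi_i$ on $(i-1,i]$ and to $0$ outside $(0,M]$. Let $m=m(s,l)$ be its mean over the interval with center $s$ and length $l$. Define
\[
\cZ_t(\xi)=\int_0^\infty\!\!\int_{|s-t|<l/2}m^2\,\frac{ds\,dl}l,\qquad
\cY_t(\xi)=3\int_0^\infty\!\!\int_{|s-t|<l/2}(t-s)\,m^2\,\frac{ds\,dl}{l^2}.
\]
The bound $|\cY_t|\le\frac32\cZ_t$ is obvious, but it is too weak to give the constant $c_*$.

\begin{lemma}\label{lem:forms}
\begin{enumerate}
\item[(a)] $\sum_i\xi_i(\cY_i-\cY_{i-1})=\sum_i\xi_i^3$ and $\sum_i\xi_i(\cZ_i-\cZ_{i-1})=0$.
\item[(b)] $|\cY_t|\le\cZ_t$ for all $t$.
\item[(c)] The forms $\cZ_j\pm\cY_j$, $0\le j\le M$, have trace at most $\log M+C$. Moreover, $\cY_0=-\cZ_0/2$, $\cY_M=\cZ_M/2$, and $\cZ_0,\cZ_M$ have Hilbert--Schmidt norm at most $C\sqrt{\log M}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Integrating over $|t-s|<l/2$ gives $\int d\xi(t)=l\,\partial_sm$ and $\int(t-s)\,d\xi(t)=l^2\partial_lm$. Therefore
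\[
\int\cZ_t\,d\xi(t)=\iint m^2\partial_sm\,ds\,dl=0,\qquad\int\cY_t\,d\xi(t)=\iint\partial_l(m^3)\,ds\,dl=-\int\xi^3.
\]
Now sum by parts.

(b) Let $s$ and $l$ be the center and the length of the smallest interval containing $t,u,v$. Expanding $m^2$ shows that the kernels of $\cZ_t$ and $\cY_t$ at $(u,v)$ are
\begin{equation}\label{eq:kernels}
\frac1{2l}\qquad\text{and}\qquad\frac{t-s}{2l^2}.
\end{equation}
Reflection about $t$ changes the sign of $\cY_t$, so it suffices to prove $\cZ_t-\cY_t\ge0$. Consider two points at distances $a,b$ from $t$. The kernel of $2(\cZ_t-\cY_t)$ equals
\[
\frac3{2\max(a,b)},\qquad\frac1{2\max(a,b)},\qquad\frac1{a+b}+\frac{b-a}{2(a+b)^2},
\]
according as both lie to the right of $t$, both lie to the left, or the first lies to the left and the second to the right. These kernels are homogeneous of degree $-1$, as in the inequalities of Hardy and Hilbert \cite[Chapter~IX]{HLP}. The unitary substitution $f(a)\mapsto e^{x/2}f(e^x)$ turns them into convolution with $\frac32e^{-|x|/2}$, $\frac12e^{-|x|/2}$ and $k-k'$, where $k(x)=1/(2\cosh(x/2))$. After Fourier transformation, the form is given by the matrices
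\[
\begin{pmatrix}6/(1+4y^2)&\pi(1+iy)/\cosh\pi y\\ \pi(1-iy)/\cosh\pi y&2/(1+4y^2)\end{pmatrix},\qquad y\in\R.
\]
The product formula for $\cosh$ gives
\[
\frac{\cosh\pi y}{1+4y^2}\ge\Big(1+\frac{4y^2}9\Big)\Big(1+\frac{4y^2}{25}\Big)\ge1+\frac{y^2}2\ge\sqrt{1+y^2}.
\]
Since $12>\pi^2$, all these matrices are positive definite.

(c) This is read off from \eqref{eq:kernels}. The two sides of $j$ contribute at most $\frac34\log M+C$ and $\frac14\log M+C$ to the trace.
\end{proof}

\subsection{A single splitting}
For $x=(x_1,\ldots,x_M)\in(\R^d)^M$, let $\bar x$ be the mean, $z_i=x_i-\bar x$, and $|x|_1=\sum|x_i|$. Put
\[
G(x)=\sum_i\kappa(x_i)-M\kappa(\bar x)=\sum_i\kappa(z_i)+3\sum_i\kappa(\bar x,z_i,z_i).
\]
A family of $\R^d$-valued functions $D_0(x),\ldots,D_M(x)$ is \emph{pinned} if $D_0=D_M=0$. We look for pinned solutions of
\begin{equation}\label{eq:div}
\sum_i(x_i-\nabla_{x_i})\cdot(D_i-D_{i-1})=\wick G.
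\end{equation}
If the components of $Q$ are quadratic forms and
\begin{equation}\label{eq:alg}
\sum_i\ip{x_i}{Q_i-Q_{i-1}}=G(x),
\end{equation}
then $\wick Q$ solves \eqref{eq:div}.

The first and the last $\eta M$ indices form the two \emph{layers}. Errors will be measured by
\begin{align*}
p(x)^2&=\sum_{i\text{ in the layers}}|x_i|^2+\eta|x|^2+\frac{|x|_1^2}{\eta M},\\
q(x)&=\sup_{|u|=1}\ \sum_{t\in\{0,M\}}\big|\wick{\cZ_t(\ip uz)}\big|+\frac1M\max_j|x_1+\dots+x_j|^2,
\end{align*}
where $\ip uz=(\ip u{z_i})_{i\le M}$. Note that $p$ is a norm. Our first solution is intended for typical $x$. It is controlled in one prescribed direction only.

\begin{lemma}\label{lem:typical}
For every $v$ with $\|v\|_*\le1$ there is a pinned quadratic solution $Q$ of \eqref{eq:alg}, with coefficients bounded by $C'$, which vanishes on $\{z=0\}$ and satisfies
\[
\ip v{\wick{Q_j}}\le\log M+C+Cq(x),\qquad0\le j\le M.
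\]
\end{lemma}
\begin{proof}
Write $v=|v|u$ with $|u|=1$, and let $\xi_i=\ip u{z_i}$. We have $\kappa(z_i)=\kappa(u)\xi_i^3+\ip{z_i}{g(z_i)}$ for a quadratic map $g$ with values in $u^\perp$. Let $\varsigma$ be the sign of $\kappa(u)$. Define $Q_j$ by subtracting from
\[
\kappa(u)(\cY_j-\varsigma\cZ_j)(\xi)\,u+\sum_{i\le j}g(z_i)+3\kappa\Big(\bar x,\sum_{i\le j}z_i,\,\cdot\,\Big)
\]
the affine function of $j$ that agrees with it at $0$ and $M$. For pinned $Q$ we may replace $x_i$ by $z_i$ on the left of \eqref{eq:alg}, and then affine functions contribute nothing. So \eqref{eq:alg} follows from Lemma~\ref{lem:forms}(a).

The second term is orthogonal to $v$, and the third is at most $Cq(x)$. For the first, note that $|v||\kappa(u)|\le\|v\|_*\le1$. By Lemma~\ref{lem:forms}(b),(c),
\[
-\wick{(\cZ_j-\varsigma\cY_j)(\xi)}\le\E(\cZ_j-\varsigma\cY_j)(\xi)\le\log M+C,
\]
because centering cannot increase the trace of a nonnegative form. The affine correction contributes at most $Cq(x)$.
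\end{proof}

Our second solution is intended for large $x$.

\begin{lemma}\label{lem:rare}
Let $Q$ be as above, and let $\omega_j\in\R^d$ be affine in $j$ with $\|\omega_j\|\le1$. There is a pinned solution $R$ of \eqref{eq:alg}, homogeneous of degree $2$ and smooth away from $0$, such that
\begin{equation}\label{eq:rare}
\big\|R_j+\tfrac12|x|^2\omega_j\big\|\le\tfrac12|x|^2+Cp(x)^2,\qquad0\le j\le M.
\end{equation}
It equals $Q$ where $|z|\le|x|/C'$. On the unit sphere, $R$ and its gradient are bounded by $C'$.
\end{lemma}
\begin{proof}
Let $V=\sum_{j=1}^{M-1}\|x_j-x_{j+1}\|_*$, so that $\|z_i\|_*\le V$. We claim that
\begin{equation}\label{eq:TV}
|G(x)|+\tfrac12|x|^2(\|z_1\|_*+\|z_M\|_*)\le\big(\tfrac12|x|^2+Cp^2\big)V.
\end{equation}
Let $k$ be the maximum of $\|z_i\|_*$ outside the layers, and let $k_0$ be the larger of its minima over the two layers. Then $V\ge\|z_1\|_*+\|z_M\|_*+2k-4k_0$. Since $|z|^2\le C|x|_1V$, the assumption on $\kappa$ gives $|G|\le k|x|^2+Cp^2V$. Since $k_0\le\min(V,C|x|_1/(\eta M))$, we also have $k_0|x|^2=k_0|z|^2+k_0M|\bar x|^2\le Cp^2V$. This proves \eqref{eq:TV}.

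Work on the unit sphere. Since $Q$ vanishes on $\{z=0\}$ and $p^2\ge\eta$, the solution $Q$ itself satisfies \eqref{eq:rare} for $|z|\le2/C'$. For $|z|\ge1/C'$, try
\[
R_j=-\tfrac12\omega_j+\lambda(x)\,n(x_j-x_{j+1}),\qquad0<j<M.
\]
Here $n$ is the gradient of a mollification of $\|\cdot\|_*$. Thus $\|n\|\le1$, and a fine enough mollification gives $\sum_j\ip{n(x_j-x_{j+1})}{x_j-x_{j+1}}\ge(1-\eta)V$ in this region. We have
\[
\sum_{j=1}^{M-1}\ip{\omega_j}{x_j-x_{j+1}}=\ip{\omega_0}{z_1}-\ip{\omega_M}{z_M}.
\]
So \eqref{eq:alg} determines a smooth $\lambda$, and $|\lambda|\le\frac12+Cp^2$ by \eqref{eq:TV}. Join the two solutions by a partition of unity and extend by homogeneity.
\end{proof}

We now combine the two lemmas. Let $\delta>0$. Let $\chi\in[0,1]$ be a fixed smooth function of $|x|^2/(\delta\La)$ that equals $0$ on $[0,1]$ and $1$ on $[2,\infty)$.

\begin{lemma}\label{lem:glue}
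Equation \eqref{eq:div} has a smooth pinned solution with
\[
\big\|D_j-(1-\chi)\wick{Q_j}-\chi R_j\big\|\le C'\,\mathbf 1\{|x|^2>\delta\La\}.
\]
\end{lemma}
\begin{proof}
Let $y(x)\in\R^{dM}$ be the vector of increments of $\chi(R-Q)$. By \eqref{eq:alg}, $\ip yx=0$. The matrix $A=(yz^{\top}-zy^{\top})/|z|^2$ is smooth and antisymmetric, satisfies $Ax=y$, and has derivatives bounded by $C'$. The vector with coordinates $\sum_k(x_k-\partial_k)A_{ik}$ is the vector of increments of a pinned family. This family solves \eqref{eq:div} with right-hand side $0$, because the operators $x_k-\partial_k$ commute. Add it to $\wick Q$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:cubic}}
\emph{Random trees.} Choose $j$ uniformly from $\{0,\ldots,\eta^{-2}-1\}$, and let $\nu$ be the least integer with $M^{\nu-1}\ge N$. The \emph{leaves} are the intervals of the grid $2^{-j}\Z$. Group them into consecutive \emph{roots} of $M^\nu$ leaves, with a uniformly chosen shift. Split each root repeatedly into $M$ equal parts. The intervals at depths $0,\ldots,\nu-1$ are called \emph{windows}. Two adjacent roots cover $[0,N+1]$, and we work within them. We construct a field for each tree and then average over the trees. This average is denoted by $\E_{\rm tree}$.

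For an interval $J$, let $y_J$ be the increment of $w$ over $J$ divided by $\sqrt{|J|}$. Put $\cH(J)=|J|^{-1/2}\wick{\kappa(y_J)}$. The variable in the proposition is the conditional expectation of $\sum_{\rm leaves}\cH(J)$ given the unit increments in $[0,N]$. So it suffices to find a field for this sum.

Let $J$ be a window with parts $J_i$, and put $x_i=y_{J_i}$. Then
\[
\sum_i\cH(J_i)-\cH(J)=|J_1|^{-1/2}\wick{G(x)}.
\]
Take a pinned solution of \eqref{eq:div}, place its values at the division points of $J$, interpolate linearly, and extend by zero. Gaussian integration by parts in $z$ shows that this is a field for the last display. The solution may depend on increments over intervals of length at least $|J|$ in the tree, since these are independent of $z$.

For a root $J$, a field for $\cH(J)$ is affine on $J$ with increment $\wick{\kappa(y_J,y_J,\cdot)}$. We let it vanish on the other root, and we add these two fields at the very end. Each is bounded by $C(1+q(x))$, where $x$ belongs to that root.

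\medskip\noindent\emph{Choice of the solutions.} Mollifying the norm gives a smooth convex function $\Phi$ with
\[
\|a\|\le\Phi(a)\le\|a\|+\eta\eps\La,\qquad\|\nabla\Phi\|_*\le1,\qquad|\nabla^2\Phi|\le C'/\La.
\]
Put $\rho_k=(1+\eps)\La-\log N+k\log M$, so that $\rho_k\ge\eps\La$. Call the tree \emph{good} if $|x|^2/2\le\rho_k$ for all $k$ and all windows of depth $k$. There are $2M^k$ such windows. So each tree is good except with probability $\La^{C'}Ne^{-(1+\eps)\La}$.

In a window of depth $k$, the sum of the fields from smaller depths is affine. Denote its values at the division points by $a_0,\ldots,a_M$. Apply Lemma~\ref{lem:glue} with
\[
r=\max\{\rho_k,\Phi(a_0),\Phi(a_M)\},\qquad\omega_j=a_j/r,\qquad v=\nabla\Phi(a_0).
\]
In a good tree, $\theta=|x|^2/(2r)\le1$. By \eqref{eq:rare} and convexity,
\[
\Phi(a_j+R_j)\le\Phi((1-\theta)a_j)+\theta r+Cp^2\le r+\theta\Phi(0)+Cp^2\le r+Cp^2.
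\]
Where $\chi<1$ we have $|\wick{Q_j}|\le C'(1+|x|^2)\le C'\delta\La$. There, Taylor's formula and Lemma~\ref{lem:typical} give
\[
\Phi(a_j+\wick{Q_j})\le r+\log M+C+Cq(x)+C'\delta\big(|a_M-a_0|+1+|x|^2\big).
\]
By convexity, these two bounds control $\Phi(a_j+D_j)$. The error in Lemma~\ref{lem:glue} is absorbed, since $p^2\ge\eta\delta\La$ where it occurs.

When we pass to a part of the window, $|a_M-a_0|$ is divided by $M$ and then grows by at most $C'(1+|x|^2)$. Its sum along a branch is thus at most $C'\sum(1+|x|^2)$. Fix $\delta$ small in terms of $C'$ and $M$, and add up the increments of $r$ along the branch leading to the leaf that starts at $t$. In a good tree, the norm of the field at $t$ is at most
\begin{equation}\label{eq:branch}
(1+\eps)\La+2\log M+C\sum_{\rm branch}b(x),\qquad b(x)=1+q(x)+\frac{|x|^2}M+p(x)^2\,\mathbf 1\{|x|^2>\delta\La\}.
\end{equation}

\medskip\noindent\emph{Estimating the error term.} We claim that, for large $\La$,
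\begin{equation}\label{eq:split}
b(y+h)\le b_0(y)+C\eta^{-1/2}p(h)^2,\qquad\E\,b_0\le C\sqrt\eta\,\log M,
\end{equation}
for some function $b_0\ge0$, where the expectation is Gaussian. By \eqref{eq:kernels},
\[
\cZ_0(\xi)=\frac12\int_0^\infty\Big(\frac1u\int_0^u\xi\Big)^2du.
\]
Use Hardy's inequality for $u\le\eta M$ and the $\ell^1$ norm for larger $u$. This shows that $\cZ_0$, evaluated on $h$ as in the definition of $q$, is at most $Cp(h)^2$. The same holds for $\cZ_M$. Every nonnegative quadratic form satisfies
\[
|\cZ(y+h)-\cZ(y)|\le\sqrt\eta\,\cZ(y)+2\eta^{-1/2}\cZ(h).
\]
Together with Lemma~\ref{lem:forms}(c) and $\sqrt{\log M}\le C\eta\log M$, this handles the first term of $q$. The supremum over $u$ costs only a constant, since it is the norm of a $d\times d$ matrix. The second term of $q$ and $|x|^2/M$ are squared norms that are bounded by $p^2$ and have expectation at most $C$. The last term of $b$ is at most $4p(h)^2+4p(y)^2\mathbf 1\{4p(y)^2\ge\eta\delta\La\}$. This proves \eqref{eq:split}.

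For $h\in L^2(\R;\R^d)$ and a window $J$, write $h_J=(|J_i|^{-1/2}\int_{J_i}h)_{i\le M}$. Next we claim that
\begin{equation}\label{eq:average}
\E_{\rm tree}\sum_{\rm branch}p(h_J)^2\le C\eta\int|h|^2.
\end{equation}
Let $A_L=L^{-1}(\int_{t-2L}^{t+2L}|h|)^2$. By Hardy's inequality, the sum of $A_L$ over dyadic $L$ is at most $C\int|h|^2$. We have $|h_J|_1^2/M\le A_{|J|}$, and a given $L$ is a window length with probability at most $\eta^2$. This handles the third term of $p^2$.

In any tree, extended periodically to $\R$, the sum of $|h_J|^2$ over the windows of the branch and their neighbors is at most $C\int|h|^2$. Indeed, the centered parts are mutually orthogonal projections of $h$, and the means are controlled by the $A_L$. This handles the second term. Finally, given $j$ and the partition at depth $k+1$, the window of depth $k$ in the branch has $M$ equally likely positions. A fixed interval of depth $k+1$ lies in one of its layers with probability at most $2\eta$. Only intervals within one window length of $t$ can do so. This handles the first term and proves \eqref{eq:average}.

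\medskip\noindent\emph{Conclusion.} All trees are functions of one finite-dimensional standard Gaussian vector, made of normalized increments of $w$ on a fine grid. Fix $t$. By Markov's inequality, the set of vectors $y$ with $\E_{\rm tree}\sum_{\rm branch}b_0\le C\sqrt\eta\La$ has measure at least $1/2$. By isoperimetry, except with probability $e^{-4\La}$, our vector equals $y+h$ with $y$ in this set and $|h|^2\le8\La$. Then \eqref{eq:split} and \eqref{eq:average} give
\[
\E_{\rm tree}\sum_{\rm branch}b\le C\sqrt\eta\,\La.
\]
Take $\eta$ small and use a union bound over $t$. By \eqref{eq:branch}, except with probability $2Ne^{-4\La}$, the good trees contribute at most $(1+2\eps)\La$ to the averaged field at every $t$.

In every tree the field is bounded by $C'\La(1+\max|x|^2)$, where the maximum is over at most $C'e^\La$ windows. Its excess over $\La^3$ therefore has expectation $O(e^{-4\La})$. So all the exceptional events together contribute at most $\La^{C'}Ne^{-(1+\eps)\La}$ to the expectation. Replacing $\eps$ by $\eps/2$ completes the proof.\qed

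\subsection{Terms of order four}
\begin{lemma}\label{lem:quartic}
Let $P_1,\ldots,P_N$ be quartic forms with coefficients bounded by $1$. For large $\La$ and $N\le e^\La$, the variable $\sum_i\wick{P_i(w(i)-w(i-1))}$ has a field with $\E(\max_t\|D(t)\|-C\La^{3/2})_+\le e^{-\La}$.
\end{lemma}
\begin{proof}
Add zero forms to make $N$ a power of $2$. For a dyadic interval $J$, put $\cH(J)=|J|^{-2}\sum_{i\in J}\wick{P_i(y_J)}$. If $J$ has halves $J',J''$, then $\cH(J')+\cH(J'')-\cH(J)$ is a polynomial of degree $4$ in $y_J$ and $z=(y_{J'}-y_{J''})/\sqrt2$. Its coefficients are $O(1/|J|)$, and its conditional mean given $y_J$ is zero. So it equals $(z-\nabla_z)\cdot g$ for a cubic polynomial map $g$ with coefficients $O(1/|J|)$. A field for it is the tent function on $J$ of height $\frac12\sqrt{|J|}\,g$. The largest interval is treated like a root above. The heights decay geometrically with $|J|$, so the total field is at most $C(1+\max_J|y_J|^3)$. A Gaussian tail bound finishes the proof.
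\end{proof}

\section{Long intervals}\label{sec:long}
The steps may have a singular distribution, so we observe the walks with a small noise. In this section, $\gamma$ denotes positive constants that may depend on the two walks and on $\sigma$, but not on $T$ or $\La$.

\begin{proposition}\label{prop:long}
Let $S,\tilde S$ be regular walks and let $\sigma\in(0,1)$. Let $T$ be large and then $\La$ large, with $L=T\La$ a multiple of both time steps. There are observations
\[
Y_0=0,\qquad Y_k=S(kL)+\nu_k,\qquad\nu_k=\sigma\sqrt\La\,\mathcal N_k+\nu_k',
\]
and similarly $\tilde Y_k$, with the properties below for all $N\le e^\La$. Here the $\mathcal N_k$ are standard Gaussian, the $\nu_k'$ are identically distributed with $|\nu_k'|\le\sigma\La$, and all these vectors are independent of each other and of $S$.
\begin{enumerate}
\item[(a)] The law of $(Y_k)_{1\le k\le N}$ is within $e^{-8\La}$ in total variation of the law of a vector $(\Gamma+U_k)_{1\le k\le N}$, where $\Gamma\sim N(0,\frac L2\Id)$ is independent of $(U_k)$. The same holds for $\tilde Y$.
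\item[(b)] $Y$ and $\tilde Y$ can be coupled so that, except with probability $CNe^{-\La}$,
\[
\inf_a\max_{0\le k\le N}\|\tilde Y_k-Y_k-a\|\le(\cc(S,\tilde S)+C\sigma)\La.
\]
\end{enumerate}
\end{proposition}

The proof takes the next three subsections.

\subsection{Extracting a Gaussian factor}
Fix $\eta\in(0,1/2)$, small in terms of $\sigma$. For $0\le\theta\le1$, put
\[
\psi_\theta(z)=(1-\theta)\varphi(z)+\theta\tilde\varphi(z)-\tfrac12(1-\eta)\,z\cdot z.
\]
Write $\tilde\varphi-\varphi=(\tilde\kappa-\kappa)/6+\sum_{|\mathbf m|=4}z^{\mathbf m}g_{\mathbf m}(z)$. Choose $\delta$ so that, on the complex polydisc of radius $4\delta$, the $g_{\mathbf m}$ are bounded and analytic and $\nabla^2\psi_\theta$ is within $\eta/10$ of $\eta\,\Id$. Let $\chi$ be a smooth even cutoff, equal to $1$ on the cube $[-\delta,\delta]^d$ and supported in twice this cube. For $g=1$ or $g=g_{\mathbf m}$, define the real function
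\[
p_\theta^g(x)=(2\pi)^{-d}\int\chi(t)g(it)\,e^{L\psi_\theta(it)-i\ip tx}\,dt.
\]

\begin{lemma}\label{lem:saddle}
For large $L$ there are probability densities $p_\theta$ and functions $w_\theta^{\mathbf m}$, bounded uniformly in $L$ and $\theta$, such that
\[
\int|p_\theta^1-p_\theta|+\sum_{\mathbf m}\int|p_\theta^{g_{\mathbf m}}-w_\theta^{\mathbf m}p_\theta|+\int_{|x|>L}p_\theta\le e^{-\gamma L}.
\]
\end{lemma}
\begin{proof}
For real $s,t$ with $s+it$ in the polydisc, $\operatorname{Re}\psi_\theta(s+it)\le\psi_\theta(s)-\eta|t|^2/3$. So we may restrict the integral to the cube, with error $e^{-\gamma L}$. If $\psi_\theta(s)\le\ip sx/L$, we may then move it to $s+i[-\delta,\delta]^d$ with a similar error, because by convexity the same inequality holds on the segment from $0$ to $s$.

Let $\gamma_0$ be small. For $|x|\le\gamma_0L$, take $s$ with $\nabla\psi_\theta(s)=x/L$. Laplace's method gives, uniformly,
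\[
p_\theta^g(x)=\frac{e^{L\psi_\theta(s)-\ip sx}}{\sqrt{\det(2\pi L\nabla^2\psi_\theta(s))}}\big(g(s)+o(1)\big)+O(e^{-\gamma L}).
\]
For $|x|>\gamma_0L$, take $s$ with $\nabla\psi_\theta(s)=\gamma_0x/|x|$. This gives $p_\theta^g(x)=O(e^{-\gamma L})$. Integration by parts also gives $p_\theta^g(x)=O((L/|x|)^{d+1})$. Hence $\int(|p_\theta^g|-Ap_\theta^1)_+\le e^{-\gamma L}$ for a constant $A$. Since $\int p_\theta^1=1$, we may take for $p_\theta$ the normalized positive part of $p_\theta^1$, and for $w_\theta^{\mathbf m}$ the ratio $p_\theta^{g_{\mathbf m}}/p_\theta$ truncated at $\pm A$.
\end{proof}

Let $V=(1-\eta)L$, and let $q_\theta$ be the convolution of $p_\theta$ with $N(0,V\Id)$.

\subsection{Coupling the smooth walks}
We couple the random walks with $N$ steps of laws $q_0$ and $q_1$. To do so, we differentiate along a curve of measures with a test function that follows a Hamilton--Jacobi flow. This device is familiar from \cite{BGL,Kuw}.

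Give paths the seminorm $\inf_a\max_k\|w_k-a\|$. Let $A$ be a closed set of paths, and put $r=(\cc(S,\tilde S)+\sigma)\La$. Let $f$ be smooth and nonincreasing, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$, with $|f'|\le2$. The test function $F_\theta=f(\dist(\cdot,A)-r\theta)$ satisfies, almost everywhere,
\[
\partial_\theta F_\theta\ge r\sum_k\|\nabla_kF_\theta\|_*,\qquad\sum_k\|\nabla_kF_\theta\|_*\le2.
\]
Let $\Psi(\theta)$ be the integral of $F_\theta$, as a function of the increments, against the $N$-th power of the signed measure $p_\theta^1*N(0,V\Id)$.

Differentiation in $\theta$ multiplies the Fourier transform of one factor by $L(\tilde\varphi-\varphi)(it)$. Let the resulting spatial derivatives fall on the Gaussian density, and apply Lemma~\ref{lem:saddle}. The total error is $O(N^2Le^{-\gamma L})$, which is at most $e^{-5\La}$ for large $T$. We obtain
\[
\Psi'(\theta)=\E\,\partial_\theta F_\theta+\E\Big[F_\theta\sum_{i=1}^N\Big(\frac L{6V^{3/2}}\wick{(\tilde\kappa-\kappa)(x_i)}+\frac L{V^2}\sum_{\mathbf m}w_\theta^{\mathbf m}(\xi_i)\,\wick{x_i^{\mathbf m}}\Big)\Big]+O(e^{-5\La}).
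\]
Here the increments are $\xi_i+\sqrt Vx_i$, where the $\xi_i$ have density $p_\theta$, the $x_i$ are standard Gaussian, and all are independent.

Condition on the $\xi_i$, and apply \eqref{eq:kappa}, Proposition~\ref{prop:cubic} and Lemma~\ref{lem:quartic}. The second expectation becomes $\E\sum_k\ip{D(k)}{\nabla_kF_\theta}$, where the expected excess of $\max_k\|D(k)\|$ over
\[
\Big(\frac{1+\eta}{1-\eta}\,\cc(S,\tilde S)+O(T^{-1/2})\Big)\La
\]
is at most $CNe^{-\La}$. This level is below $r$ for small $\eta$ and large $T$. Hence $\Psi'\ge-CNe^{-\La}$. Integrating and using Lemma~\ref{lem:saddle} again,
\[
q_0^{\otimes N}(A)\le q_1^{\otimes N}\{\dist(\cdot,A)\le r+1\}+CNe^{-\La}.
\]
By Strassen's theorem, the smooth walks can be coupled within distance $r+1$, except with probability $CNe^{-\La}$.

\subsection{Returning to the original walks}
Let $H$ be the set on which the characteristic function of one step of $S$ has modulus $1$. It is a closed subgroup of $\R^d$. It is discrete because the covariance is nonsingular. Some bounded random vector has a characteristic function that vanishes on $H\setminus\{0\}$: take a combination of vectors dual to a basis of $H$, with independent coefficients uniform on $[-\pi,\pi]$. Let $\nu'$ be the sum of $\lfloor\sigma'\La\rfloor$ independent copies of it, with $\sigma'$ so small that $|\nu'|\le\sigma\La$. Put $\nu=\sigma\sqrt\La\,\mathcal N+\nu'$.

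For small $\delta'$ there is a compact set $K$, independent of $\La$ and at distance at least $2\delta'$ from $H\setminus\{0\}$, such that the characteristic function of $\nu$ satisfies $\int_{K^c}|\hat\nu|\le e^{-11\La}$.

Let $B=S(L)$, $B'\sim q_0$, $\Gamma\sim N(0,\frac L2\Id)$ and $\nu$ be independent. The characteristic functions of the pairs $(B+\nu,B+\Gamma)$ and $(B'+\nu,B'+\Gamma)$ differ at $(s,t)$ by
\[
\big(\E e^{i\ip{s+t}B}-\E e^{i\ip{s+t}{B'}}\big)\,\hat\nu(s)\,e^{-L|t|^2/4}.
\]
For $s\in K$ and $|t|\le\delta'$, the first factor is at most $e^{-\gamma L}$. If $s+t\in[-\delta,\delta]^d$, this follows from Lemma~\ref{lem:saddle}. Otherwise both of its terms are that small, the first because $s+t$ stays in a compact set disjoint from $H$. So, for large $T$, the densities of the two pairs differ by at most $e^{-10\La}$. Both pairs have mass at most $e^{-\gamma L}$ outside a ball of radius $CL$. Their total variation distance is therefore at most $e^{-9\La}$.

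Now replace the increments $S(kL)-S((k-1)L)$ by copies of $B'$, in the order $k=N,\ldots,1$. When the $k$-th increment is replaced, the next one, if present, already contains an independent summand distributed as $\Gamma$. The observations thus depend on the $k$-th increment only through the pair just considered. Hence $Y$ is within $Ne^{-9\La}$ in total variation of the smooth walk plus noise. This proves (a). Since $\P[|\nu|>3\sigma\La]\le e^{-\La}$, the coupling of the smooth walks proves (b).\qed

\section{Short intervals}\label{sec:short}
In proving Theorem~\ref{th:tail} we may assume that $\|a\|=\max_{v\in\mathcal V}\ip va$ for a finite symmetric set $\mathcal V$. Indeed, such norms approximate any norm within a factor close to $1$, and $c_*$ changes by at most the same factor.

Divide both time and space by $\La$. Cut the rescaled time axis into \emph{cells} of length $\eps^2$, and assume that $\eps^2\La$ is a multiple of all time steps involved. Let $\zeta\le\eps$ be the reciprocal of an integer, and let $T$ be a multiple of $\eps^2/\zeta$. The \emph{layers} of $[0,T]$ are its two end intervals of length $\zeta T$.

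A walk with exponential tails may jump up and down within one cell, so we record the extremes as well as the endpoints. For a path $f$ on $[0,T]$, let $\pi f$ be the finite list consisting of its values at the ends of the cells and the maxima of $\ip vf$, $v\in\mathcal V$, over each cell. Let $\dd(f,g)$ be the largest distance between corresponding entries of $\pi f$ and $\pi g$. Then $\dd(f,g)\le\sup\|f-g\|$. Conversely, on each cell,
\begin{equation}\label{eq:dsup}
\sup\|f-g\|\le\dd(f,g)+\osc g,
\end{equation}
where $\osc$ is the diameter of the range.

A path $f$ is \emph{$k$-calm} if $\dd(f,h)<k\eps^3$ for some path $h$ with
\begin{equation}\label{eq:calm}
\sum_{\text{cells in the layers}}(\osc h)^2\le\eps^6,\qquad\osc_{[0,T]}h\le\eps^2\zeta\sqrt T.
\end{equation}
Throughout this section, $S$ and $\tilde S$ are regular walks with $\cc(S,\tilde S)<\rho\le\eps^4$. The threshold for ``large $T$'' may depend on the two walks and on all parameters. The constants $C$ do not.

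\subsection{Deterministic paths}
A \emph{polygon} is a continuous piecewise linear path. For a polygon $f$ with mean slope $s$, define its action and its excess action by
\[
\cI(f)=\int_0^TI(f'),\qquad\cE(f)=\cI(f)-TI(s).
\]

\begin{lemma}\label{lem:det}
Let $T$ be large. Let $f$ be a polygon with $\cI(f)\le1$, and let $\|a_0\|,\|a_1\|\le\rho$. There is a polygon $g$ with
\[
g(0)=f(0)+a_0,\qquad g(T)=f(T)+a_1,\qquad\tilde\cE(g)\le\cE(f),\qquad\dd(f,g)\le C\rho.
\]
If $f$ is $2$-calm, we can achieve $\dd(f,g)\le(1+C\sqrt\eps)\rho$.
\end{lemma}
\begin{proof}
\emph{The general case.} The mean slopes $s$ of $f$ and $\tilde s$ of $g$ satisfy $|s|\le2/\sqrt T$ and $|\tilde s-s|\le C\rho/T$. By Taylor's formula and \eqref{eq:kappa}, for large $T$,
\begin{equation}\label{eq:chord}
|I(s)-\tilde I(\tilde s)|\le C\rho T^{-3/2},\qquad|\nabla I(s)-\nabla\tilde I(\tilde s)|\le C\rho T^{-1}.
\end{equation}
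Put $I_s(z)=I(s+z)-I(s)-\ip{\nabla I(s)}z$. Then $E:=\cE(f)=\int I_s(f'-s)$, and
\begin{equation}\label{eq:coercive}
I_s(z)\ge C^{-1}\min(|z|^2,|z|).
\end{equation}
We claim that, whenever $I_s(z)<\infty$, there is $\tilde z$ with
\[
|\tilde z-z|\le C\rho I_s(z),\qquad\tilde I_{\tilde s}(\tilde z)\le(1+C\rho/\sqrt T)\,I_s(z).
\]
If $|z|\le20/\sqrt T$, take $\tilde z=z$. In this range both Hessians are close to $\Id$, and they differ by at most $C\rho/\sqrt T$. For larger $z$, each of $I(s+z)$, $1/T$ and $|z|/\sqrt T$ is at most $CI_s(z)$. Take $u$ from \eqref{eq:move} at the point $s+z$, and put $\tilde z=z+u+s-\tilde s$. Then
\[
\tilde I_{\tilde s}(\tilde z)-I_s(z)\le I(s)-\tilde I(\tilde s)+\ip{\nabla I(s)-\nabla\tilde I(\tilde s)}z-\ip{\nabla\tilde I(\tilde s)}{\tilde z-z},
\]
and the claim follows from \eqref{eq:chord}.

Apply the claim to the step function $z=f'-s$. The mean $w$ of $\tilde z$ satisfies $|w|\le C\rho E/T$. Define $g$ by $g'=\tilde s+(1-\lambda)(\tilde z-w)$, where $\lambda=A\rho/\sqrt T$. By convexity,
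\[
\tilde\cE(g)\le(1-\lambda)(1+C\rho/\sqrt T)E+T|w|^2/\lambda\le E
\]
if the constant $A$ is large. By \eqref{eq:coercive}, $\int|z|\le C\sqrt{TE}$. So $g-f$ is within $C\rho\sqrt E$ of the affine path from $a_0$ to $a_1$. This proves the first assertion. It also proves the second if $\cI(f)\le\eps$.

\emph{The calm case.} We first arrange that $|f'|\le C\eps$ on the layers, without changing $\pi f$ or increasing the action. On a cell of a layer we have $\osc f\le5\eps^3$. Interpolate $f$ linearly between the ends of the cell and times at which the functionals $v\in\mathcal V$ attain their maxima. Then keep the increments of these at most $|\mathcal V|+1$ pieces, and choose their durations to minimize the action. The longest piece has slope at most $s_0=C\eps$. Lengthening a piece of slope $y$ lowers its action at the rate $\ip y{\nabla I(y)}-I(y)$, with one-sided radial derivatives understood. This rate increases along rays. By \eqref{eq:regular} and convexity, it lies between $|y|^2/4$ and $|y|^2$ for small $y$. So at the minimum no piece has slope above $3s_0$, since it could otherwise borrow time from the longest one. We may assume that still $\cI(f)>\eps$.

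Next we construct a polygon $f_1$ with $\tilde\cI(f_1)\le\cI(f)$. Let $h_1$ be the linear interpolation of the path $h$ in \eqref{eq:calm} at the ends of the cells. On the layers, $h_1$ has slopes at most $C\eps$ and action at most $C\eps^4$, and it is within $C\eps^3$ of $f$. On a layer where the action of $f$ exceeds $\eps$, put $f_1'=(1-\rho)f'+\rho h_1'$. By convexity and \eqref{eq:ratio}, the new action there is at most $(1+C\eps\rho)(1-\rho/2)\le1$ times the old one. Everywhere else put $f_1'=f'+u$, with $u$ from \eqref{eq:move}.

Then $f_1-f$ is within $C\eps\rho$ of a curve $U$ that is constant on the layers and has $\|\cdot\|$-length at most $2\rho$. Choose the constant of integration so that the midpoint of this curve, by length, is $0$. Then $\|U\|\le\rho$.

Finally, put $\lambda=\rho/(\eps\zeta\sqrt T)$ and
\[
g=f_1-\lambda(f_1-f_1(0))+k.
\]
Here $k$ is affine on each layer, vanishes between them, and gives $g$ the required endpoints. By \eqref{eq:calm}, the second term is at most $C\eps\rho$. So $g-f$ is everywhere within $C\eps\rho$ of a convex combination of $U$, $a_0$ and $a_1$. Thus $\dd(f,g)\le(1+C\eps)\rho$. Since $|k'|\le C\rho/(\zeta T)$, convexity gives
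\[
\tilde\cI(g)\le(1-\lambda)\cI(f)+\lambda^{-1}\int|k'|^2\le\cI(f)-\frac\rho{\zeta\sqrt T}+\frac{C\eps\rho}{\sqrt T}.
\]
As $\zeta$ is small, \eqref{eq:chord} shows that $\tilde\cE(g)\le\cE(f)$.
\end{proof}

\subsection{Local coupling}
Fix a constant $C_0$ that exceeds the constants in Lemma~\ref{lem:det} by $10$. Call paths $f,g$ \emph{matched} if $\dd(f,g)\le C_0\rho$ and, in case $f$ is $1$-calm, $\dd(f,g)\le(1+C_0\sqrt\eps)\rho$. This is a closed relation between the lists $\pi f$ and $\pi g$.

Let $F(u)=S(u\La)/\La$ for $0\le u\le T$. The list $\pi F$ satisfies a large deviation principle with speed $\La$ and good rate function
\begin{equation}\label{eq:LDP}
\cJ(x)=\lim_{\tau\downarrow0}\ \inf\{\cI(f):f\text{ a polygon},\ f(0)=0,\ \dd(\pi f,x)<\tau\}.
\end{equation}
For the lower bound, apply Cram\'er's theorem on short subintervals of the linear pieces of $f$. The maximal inequality controls the oscillation on these subintervals, and it also gives exponential tightness. For the upper bound, interpolate $F$ at the ends of the cells and at the maximizing times. The number of choices for these times is polynomial in $\La$. For each choice, the vertex values that put $\pi F$ in a given closed ball form a compact convex set, and the Chernoff bound applies.

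Let $0<\sigma_1\le\sigma\le\eps\rho$. Let $\mu_y$ be the law of $F$ reweighted by $\exp\{-\La|F(T)-y|^2/(2\sigma_1^2)\}$ and normalized. Put
\[
z(y)=\min_b\big\{TI(b/T)+|b-y|^2/(2\sigma_1^2)\big\}.
\]

\begin{lemma}\label{lem:local}
Let $T$ be large and then $\La$ large. Suppose that $\|a_0\|\le\rho$ and $\|a_0+\tilde y-y\|\le\rho-C\sigma$. Then $\mu_y$ and $\tilde\mu_{\tilde y}$ can be coupled so that $F$ and $\tilde F+a_0$ are matched, except with probability $\delta+\tilde\delta$, where
\[
\delta=e^{-(1-2\eps-z(y))\La},\qquad\tilde\delta=e^{-(1-2\eps-\tilde z(\tilde y))\La}.
\]
\end{lemma}
\begin{proof}
We may assume that $z(y),\tilde z(\tilde y)\le1$. By compactness it suffices to consider sequences $\La\to\infty$ along which $y,\tilde y,a_0$ converge. We use the same letters for their limits. By Varadhan's lemma, the rate function of $\pi F$ under $\mu_y$ is
\[
\cJ_y(x)=\cJ(x)+|x(T)-y|^2/(2\sigma_1^2)-z(y).
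\]
Let $b_*$ be the minimizer in the definition of $z(y)$. It satisfies $|b_*-y|\le2\sigma$. We have $\cJ_y(x)\ge\cJ(x)-TI(x(T)/T)$, with equality if $x(T)=b_*$. By \eqref{eq:coercive}, the only zero of $\cJ_y$ is the segment from $0$ to $b_*$. Call a list \emph{central} if it is within $\sigma$ of this segment. We use the same terms for $\tilde S$.

Take a box outside which $\pi F$ has $\mu_y$-probability at most $\delta$, and cover it by finitely many closed sets of diameter at most $\sigma$. Given a set $A$ of lists, let $x$ minimize $\cJ_y$ over those covering sets that meet $A$. Only finitely many points $x$ are needed as $A$ varies. Thus, uniformly in $A$,
\[
\mu_y(A)\le\delta/2+e^{-(\cJ_y(x)-o(1))\La},
\]
after enlarging the box if necessary. If there is no such $x$, or if $\cJ_y(x)+z(y)>1-\eps$, then $\mu_y(A)\le\delta$.

Otherwise, suppose that $x$ is not central, so that $\cJ_y(x)>0$. For any $\tau>0$ there is a polygon $f$ within $\sigma$ of $x$ with
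\[
\cI(f)\le1,\qquad|f(T)-y|\le2\sigma,\qquad\cE(f)\le\cJ_y(x)+\tau.
\]
Lemma~\ref{lem:det} gives a polygon $g$ from $a_0$ to $a_0+\tilde b_*$. By \eqref{eq:coercive}, $g$ is within $C\sqrt T$ of its chord. Move it a fraction $\lambda=\sigma/(C\sqrt T)$ of the way towards the chord. This displaces it by at most $\sigma$. For the new polygon and small $\tau$,
\[
\tilde\cJ_{\tilde y}(\pi(g-a_0))\le\tilde\cE(g)\le(1-\lambda)(\cJ_y(x)+\tau)<\cJ_y(x).
\]
All lists within $\sigma$ of $\pi g$ are matched with a point of $A$. The large deviation lower bound now gives
\begin{equation}\label{eq:hall}
\mu_y(A)\le\tilde\mu_{\tilde y}(\mathcal R(A))+\delta,
\end{equation}
where $\mathcal R(A)$ is the set of lists whose translates by $a_0$ are matched with a point of $A$. The same argument works with the two walks interchanged, since a path within $2C_0\rho$ of a $1$-calm path is $2$-calm.

It remains to treat a central $x$. Apply the interchanged argument to the complement $B$ of $\mathcal R(A)$. Its minimizer cannot be central, for then some point of $A$ would be matched with some point of $B$. Hence $\tilde\mu_{\tilde y}(B)\le1-\mu_y(A)+\tilde\delta$. This is \eqref{eq:hall} with $\tilde\delta$ in place of $\delta$. Strassen's theorem completes the proof.
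\end{proof}

\subsection{Global coupling}
\begin{proposition}\label{prop:step}
Let $T$ be large and then $\La$ large, and let $N\le e^\La$. There are a coupling of $S$ and $\tilde S$ and a random vector $a$ with the following property, except with probability $Ne^{-(1-3\eps)\La}$. On each window $[(k-1)T,kT]$, $1\le k\le N$, the paths $S(\La\,\cdot)/\La$ and $\tilde S(\La\,\cdot)/\La-a$ are matched.
\end{proposition}
\begin{proof}
Choose $\sigma\le\eps\rho$ small compared with $\rho-\cc(S,\tilde S)$. Couple $Y$ and $\tilde Y$ by Proposition~\ref{prop:long}(b), and let $\La a$ attain the infimum there. We construct the walks window by window. Suppose that they are known up to time $(k-1)L$, and put $a_0=(\tilde S-S)((k-1)L)/\La-a$. Consider the conditional law of the next rescaled piece $F$ of $S$, given $Y$ and the past of $S$, and the corresponding law for $\tilde S$. Draw the two pieces from a measurably chosen coupling of these laws that maximizes the probability that $F$ and $\tilde F+a_0$ are matched. By induction, $(S,Y)$ and $(\tilde S,\tilde Y)$ have the correct laws.

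To estimate this probability, we approximate the conditional laws by mixtures of the measures $\mu_y$. The vector $(Y_j-S(jL)+S(jL)-S(kL))_{j>k}$, that is $(Y_j-S(kL))_{j>k}$, is independent of everything up to time $kL$. Replace it by $(\Gamma+U_j)$ as in Proposition~\ref{prop:long}(a). This changes the conditional law of $F$ by at most $2e^{-8\La}$ in expected total variation. Now condition also on $(U_j)$ and $\nu_k'$. The information about $F$ then consists of
\[
F(T)+\sigma\mathcal N_k/\sqrt\La\qquad\text{and}\qquad F(T)+\Gamma/\La.
\]
(For $k=N$ we add the second observation artificially.) So the conditional law is $\mu_y$, where $\sigma_1^{-2}=\sigma^{-2}+2/T$ and $y$ is the precision-weighted mean of the two observations. The vector $y$ equals $F(T)$ plus an independent Gaussian vector with covariance $\sigma_1^2\Id/\La$. It therefore satisfies a large deviation principle with the continuous good rate function $z$.

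The same applies to $\tilde S$. Draw $y$ and $\tilde y$ from the two mixing measures, conditionally independently. Suppose that the coupling of $Y$ and $\tilde Y$ was successful. Then $\|a_0\|$ and $\|a_0+\tilde y-y\|$ are at most $\cc(S,\tilde S)+C\sigma$, except on an event of probability $Ce^{-\La}$ on which one of the noises is large. So Lemma~\ref{lem:local} applies. By Varadhan's lemma,
\[
\E\min\big(1,e^{-(1-2\eps-z(y))\La}\big)\le e^{-(1-2\eps-o(1))\La},
\]
and likewise for $\tilde y$. Sum over $k$ and add the exceptional probability from Proposition~\ref{prop:long}(b).
\end{proof}

\section{Proof of the main results}\label{sec:final}

\subsection{Proof of Theorem~\ref{th:tail}}
We choose the parameters in the following order. Given $\eps$, take $\zeta\le\eps^5$ and an integer $J\ge\eps^{-5}\zeta^{-2}$, and put $P=J/\zeta$. Take a multiple $m$ of $P$ so large that $\rho=(c_*+\eps)/m$ satisfies $C_0P\rho\le\eps^4$. Let $S^0,\ldots,S^m$ be given by Lemma~\ref{lem:chain}. Take a multiple $T_0$ of $\eps^2/\zeta$ that is large enough for all $m$ consecutive pairs, and put $T_j=2^jT_0$. Finally, let $\La$ be large and $n\le e^\La$.

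Consider the $P$ grids
\[
T_j(\Z+k\zeta),\qquad1\le j\le J,\quad0\le k<1/\zeta.
\]
Couple $S^{i-1}$ with $S^i$ by Proposition~\ref{prop:step}, using these grids cyclically. Do this on windows covering $[-2T_J,n/\La+2T_J]$, and glue the $m$ couplings together. Except with probability $ne^{-(1-4\eps)\La}$, the following three statements hold for the rescaled paths.
\begin{enumerate}
\item[(i)] All $m$ couplings succeed.
\item[(ii)] The oscillation of $S^m=W$ on each cell is at most $C\eps$.
\item[(iii)] On the $T_J$-neighborhood of each cell, each $S^i$ is within $\dd$-distance $\eps^4$ of a polygon $h$ whose action, for the rate function of $S^i$, is at most $2$.
\end{enumerate}
Statement (iii) follows from \eqref{eq:LDP}.

Fix a cell meeting $[0,n/\La]$ and one cycle of $P$ consecutive couplings. Let $h$ be the polygon in (iii) for the first walk of the cycle. By (i), every walk of the cycle is within $\dd$-distance $2\eps^4$ of a translate of $h$. So it is $1$-calm on each window around our cell on which $h$ satisfies \eqref{eq:calm}. We count the grids for which \eqref{eq:calm} fails.

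By \eqref{eq:regular}, a layer with $\sum(\osc h)^2>\eps^6/2$ carries action at least $\eps^4/C$. For fixed $j$, the left layers of the $1/\zeta$ windows containing our cell are disjoint, and so are the right layers. Hence the first condition in \eqref{eq:calm} fails for a proportion at most $C\zeta\eps^{-4}\le C\eps$ of the grids.

Again by \eqref{eq:regular}, $h'$ is the sum of a function with $L^2$ norm at most $C$ and a function with $L^1$ norm at most $C$. Let $o_j$ be the oscillation of $h$ on the $T_j$-neighborhood of our cell. Hardy's inequality gives $\sum_jo_j^2/T_j\le C$. So the second condition fails for at most $C\eps^{-4}\zeta^{-2}\le C\eps J$ values of $j$.

We now add up the errors on our cell. After a translation that does not depend on the cell, the $\dd$-distance between $S^0$ and $S^m$ there is at most
\[
m\rho\,(1+C_0\sqrt\eps+CC_0\eps)\le c_*+C\sqrt\eps.
\]
By \eqref{eq:dsup} and (ii), a bound of the same form holds in the supremum norm. Hence
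\[
\P\Big[\inf_a\max_{0\le k\le n}\|S_k-W(k)-a\|>(c_*+C\sqrt\eps)\La\Big]\le ne^{-(1-4\eps)\La}.
\]
This is trivial for $n>e^\La$. Replace $\La$ by $\La/(1-4\eps)$, rounded up to an admissible value. Since $\eps$ is arbitrary, the theorem follows.\qed

\subsection{Proof of Theorem~\ref{th:main}}
By Lemma~\ref{lem:lower}, only the upper bound remains. Divide the time axis into consecutive intervals: for $k=1,2,\ldots$, a \emph{buffer} of length $k^6$ followed by a \emph{block} of length $2^k$. Couple the increments on these intervals independently by Theorem~\ref{th:tail}. Use $\La=8\log k$ on the buffer and $\La=k\log2+2\log k$ on the block, with $\eps\to0$ slowly. By the Borel--Cantelli lemma, the following holds a.s.\ for large $k$. The error accumulated within the $k$-th buffer is $O(\log k)$. The error accumulated within the $k$-th block stays within $r_k=(c_*+o(1))k\log2$ of a vector $a_k$ determined by that block. In particular, $\|a_k\|\le r_k$.

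We use the buffers to remove the vectors $a_k$. Define a process $W^\circ$ by concatenating the Brownian pieces and adding a linear drift on each buffer. If $e_k$ is the value of $S-W^\circ$ at the start of the $k$-th buffer, let the total drift on it be $d_k=e_k+a_k$. Up to $O(\log k)$, the error then moves linearly from $e_k$ to $-a_k$ on the buffer, and it has norm at most $r_k$ on the block. Hence, a.s., $d_k=O(k)$ and
\[
\limsup_{n\to\infty}\frac1{\log n}\max_{j\le n}\|S_j-W^\circ(j)\|\le c_*.
\]

Condition on all blocks and on everything constructed on earlier buffers. Then $d_k$ is fixed, and on the $k$-th buffer $W^\circ$ is a Brownian motion with constant drift. Its total variation distance from Brownian motion is at most $|d_k|/k^3$. A maximal coupling replaces it by a Brownian piece independent of the conditioning. Together with the blocks, these pieces form a Brownian motion $W$. The conditional probabilities of disagreement are a.s.\ $O(k^{-2})$. By the conditional Borel--Cantelli lemma, only finitely many pieces are changed. So $W-W^\circ$ is eventually constant.\qed

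\subsection{Proof of Corollary~\ref{cor:bounded}}
Let $B=1$, $\|v\|_*=1$ and $\lambda>0$. The variable $\xi=\ip vX$ takes values in $[-1,1]$. Denote its variance by $w$. Bernstein's estimate gives $\varphi(\lambda v)\le w\lambda^2/(2(1-\lambda/3)_+)$.

For the lower bound, take the quadratic polynomial that meets $e^{\lambda x}$ at $x=-1$ and is tangent to it at $x=w$. It lies below $e^{\lambda x}$ on $[-1,\infty)$. Taking expectations gives
\[
\varphi(\lambda v)\ge\log\frac{e^{\lambda w}+we^{-\lambda}}{1+w}.
\]
By Jensen's inequality, the derivative of the right-hand side satisfies
\[
w-\frac{w(1+w)}{e^{(1+w)\lambda}+w}\ge w(1-e^{-\lambda})\ge w\big(1-(1+\lambda/2)^{-2}\big).
\]
Integrating yields $\varphi(\lambda v)\ge w\lambda^2/(2+\lambda)$. Thus \eqref{eq:bern} holds with $c=1/4$. For $X=\pm1$, the expression in \eqref{eq:cstar} tends to $1/4$ as $t\to\infty$.\qed

\end{document}
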